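# Moduli spaces of complete minimal surfaces, and Willmore surfaces of every conformal type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a compact Riemann surface $\Sigma$ of genus $g$, together with $r$ ends and their multiplicities. We prove that the space of complete minimal surfaces in $\mathbb R^3$ with these data and total curvature $-4\pi d$ has the integral homology of $\mathrm{Map}(\Sigma,SO(3))$ in degrees at most $d-14g-6r$. We also prove that every $\Sigma$ is the compactification of a complete minimal surface whose ends are all embedded and planar. Hence every compact Riemann surface has a conformal Willmore immersion into $\mathbb R^3$, in every regular homotopy class. Finally, we determine the weak homotopy type of the space of all nonflat complete minimal immersions of finite total curvature of an affine curve into $\mathbb R^n$. This answers questions of Alarcón, Forstnerič and Lárusson.

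## 1. Introduction

Throughout, $\Sigma$ is a compact connected Riemann surface of genus $g$, with canonical bundle $K$ and universal cover $\widetilde\Sigma$. Immersions have no branch points. We write $\mathbf A=\{z\in\mathbb C^n\setminus0:\sum z_j^2=0\}$, with $n=3$ except in Theorem C.

### Previous results

An orientable complete minimal surface of finite total curvature is conformally $M=\Sigma\setminus E$, with $E$ finite and nonempty [Os]. Pirola [Pir] proved that every such $M$ occurs. Alarcón and López [AL1, AL2] proved Runge and Mittag-Leffler theorems for these surfaces. Their theorems require at least one end of uncontrolled multiplicity.

Alarcón, Forstnerič and Lárusson [AFL] began the homotopy theory. Let $\mathrm{CMI}_*(M,\mathbb R^n)$ be the space of nonflat complete conformal minimal immersions of finite total curvature, with the compact-open topology. They proved that it is weakly equivalent to the space $\mathscr A^1(M,\mathbf A)$ of algebraic $\mathbf A$-valued 1-forms. They left open the homotopy type of these spaces, including their path components, and asked whether $\mathscr A^1(M,\mathbf A)$ is locally contractible.

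In those spaces the total curvature can jump along a path. The classical moduli spaces have fixed total curvature and are finite dimensional. For them there are local structure theorems, such as [PR], and descriptions of special cases, such as [KS]. I know of no earlier general determination of their components or homology.

### Fixed total curvature

Let $E=p_1+\dots+p_r$ consist of $r\ge1$ distinct points. Let $D=\sum m_jp_j$ have even degree, with all $m_j\ge2$, and define $d$ by
$$2d=2g-2+\deg D .$$
Let $\mathcal M(\Sigma,D)$ be the space of conformal minimal immersions $u:M\to\mathbb R^3$, modulo translations, for which $\partial u$ has a pole of order exactly $m_j$ at $p_j$. These are the complete minimal surfaces of finite total curvature with an end of multiplicity $m_j-1$ at $p_j$. Their total curvature is $-4\pi d$.

Let $\mathcal F(\Sigma,D)$ be the space of continuous, nowhere vanishing null sections of $K(D)^{\oplus3}$. It is nonempty (see §3). Since $\mathbb R_{>0}\times SO(3)$ acts simply transitively on $\mathbf A$, it is homotopy equivalent to $\mathrm{Map}(\Sigma,SO(3))$.

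**Theorem A.** *For every $\Sigma$ and $D$, the map $u\mapsto2\partial u$ induces isomorphisms*
$$H_i(\mathcal M(\Sigma,D);\mathbb Z)\;\cong\;H_i(\mathcal F(\Sigma,D);\mathbb Z)\;\cong\;H_i(\mathrm{Map}(\Sigma,SO(3));\mathbb Z)$$
*for $i\le d-14g-6r$.*

This is an analogue for minimal surfaces of Segal's theorem on rational functions [Se]. No genericity is assumed. The coefficient of $d$ is optimal (Remark 4.1).

**Corollary.** *Suppose $d\ge14g+6r$.*

1. *The space $\mathcal M(\Sigma,D)$ has exactly $2^{2g}$ components. In particular, the conformal type and the multiplicities of all the ends can be prescribed. In the range of Theorem A, the Betti numbers of each component are the coefficients of $(1+t)(1+t^3)/(1-t^2)^{2g}$.*
2. *Let $(\Sigma,p_1,\dots,p_r)$ vary, with $g$ and the $m_j$ fixed. The surfaces form exactly two deformation classes if $g\ge1$ and all $m_j$ are even, and exactly one otherwise.*

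### Embedded ends and Willmore surfaces

Theorem A says nothing when every end is embedded, since then $d=g-1+r$. In that case we prove an existence theorem.

**Theorem B.** *For every $\Sigma$ and every spin structure on $\Sigma$, there are a set $E$ of at most $208g+24$ points and a nonflat complete conformal minimal immersion $\Sigma\setminus E\to\mathbb R^3$ inducing that spin structure, each of whose ends is embedded and planar. It is the real part of a null immersion with simple poles.*

*Consequently, every immersion $\Sigma\to\mathbb R^3$ is regularly homotopic to a conformal Willmore immersion with $\int H^2\,dA\le4\pi(208g+24)$.*

Garsia [Ga] proved that every $\Sigma$ embeds conformally in $\mathbb R^3$. Bryant [B1] proved that every $\Sigma$ has a conformal minimal immersion into $S^4$, and hence a conformal Willmore immersion into $\mathbb R^4$.

In $\mathbb R^3$, examples with embedded planar ends were constructed in genus zero and one [B2, Co, KS]. Minimizing the Willmore energy in a conformal class gives smooth surfaces under an energy bound [KuS], and possibly branched ones in general [KL, Ri]. These minimizers need only be critical within their conformal class. To my knowledge, Theorem B is the first to give unbranched Willmore surfaces of every conformal type in $\mathbb R^3$.

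Linear growth of the energy in $g$ is unavoidable. Li and Yau [LY] give $\int H^2\,dA\ge2\pi(g-1)\lambda_1$, where $\lambda_1$ is the first eigenvalue of the hyperbolic metric. By [BBD], $\lambda_1$ can stay bounded away from zero as $g\to\infty$.

### Unbounded total curvature

We write $\mathscr A$, $\mathscr O$ and $\mathscr C$ for spaces of algebraic, holomorphic and continuous maps, with the compact-open topology. A superscript $1$ indicates 1-forms. ANR means absolute neighbourhood retract.

**Theorem C.** *Let $M$ be a smooth connected affine curve and $n\ge3$.*

1. *The inclusion of $\mathrm{CMI}_*(M,\mathbb R^n)$ in the space of all nonflat conformal minimal immersions $M\to\mathbb R^n$ is a weak homotopy equivalence. Both spaces have the weak homotopy type of $\mathscr C(M,\mathbf A)$.*
2. *The space $\mathscr A^1(M,\mathbf A)$ is an ANR, hence locally contractible. Its inclusion in $\mathscr O^1(M,\mathbf A)$ is a homotopy equivalence.*
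3. *If $X$ is an affine algebraic manifold and $Y$ is a flexible algebraic manifold, then $\mathscr A(X,Y)$ is an ANR. Its inclusion in the union of the components of $\mathscr O(X,Y)$ that it meets is a homotopy equivalence.*

### Methods

Theorems A and B rest on one observation. By Serre duality, a degeneracy of the period problem produces a multivalued spinor whose Wronskian with the original spinor is single valued.

For Theorem A, this bounds the corank of the period quadrics, as in the Petri argument of Brill–Noether theory. We combine the bound with Agrachev's approach to real quadrics [Ag] and a resolution in the style of Vassiliev [Va].

For Theorem B, it shows that inserting small clusters of two or four ends removes every obstruction to deformation. Our use of the implicit function theorem at a degenerate configuration is in the spirit of Traizet [Tr].

## 2. Real equations of high rank

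Coefficients are integral, and $H_c^*$ is sheaf cohomology with compact supports. We use two standard facts.

- **Duality.** If $C$ is closed in an oriented $m$-manifold $X$, then $H_j(X,X\setminus C)\cong H_c^{m-j}(C)$.
- **Leray bound.** Suppose a locally compact space $X$ maps to a manifold of real dimension $t$. If $H_c^l$ of every fibre vanishes for $l>l_0$, then $H_c^l(X)=0$ for $l>l_0+t$. This holds with coefficients in any sheaf.

**Lemma 2.1.**

1. *If $h$ is continuous on an open set $O\subset\mathbb R^{m'}$, then $\{(v,v')\in\mathbb R^\rho\times O:|v|^2+h(v')\le0\}$ has $H_c^l=0$ for $l>m'$.*
2. *Let $Q$ be a polynomial of degree at most two on a complex affine space of real dimension $m$. If its quadratic part has rank at least $\rho$, then $H_c^l(\{\Re Q\le0\})=0$ for $l>m-\rho$. If $Q$ has no critical point, these groups vanish for all $l$.*

*Proof.* The set in (1) maps properly onto $\{h\le0\}\subset O$, with closed balls or points as fibres. This proves (1). The first assertion of (2) follows by completing squares.

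If $Q$ has no critical point, then $Q=z_1^2+\dots+z_k^2+z_{k+1}$ in suitable affine coordinates. So $\{\Re Q\le0\}$ is homeomorphic to a closed half-space, whose compactly supported cohomology is zero. ∎

The next lemma does not require the zero set to be smooth.

**Lemma 2.2.** *Let $U\subset\mathbb R^m$ be open and semialgebraic, let $\Pi:U\to\mathbb R^b$ be polynomial, and let $Z=\Pi^{-1}(0)$. Suppose that for every unit vector $\xi\in\mathbb R^b$:*

*(i) $H_c^l(\{x\in U:\xi\cdot\Pi(x)\le0\})=0$ for $l>m-\rho$;*

*(ii) at every critical point of $\xi\cdot\Pi$ in $U$, the Hessian has at least $\rho$ positive eigenvalues.*

*Then $H_j(U,Z)=0$ for $j<\rho-b$. If $\rho>b$, then also $H^b(U,U\setminus Z)\cong H^0(U)$.*

*Proof.* We may assume $b>0$. Let $\mathbb B\subset\mathbb R^b$ be the closed unit ball and $\mathbb S$ its boundary. Put $q(x,\xi)=\xi\cdot\Pi(x)$ on $U\times\mathbb S$. For $O\subset U$ open, let
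$$\Omega_O=\{q>0\}\cap(O\times\mathbb S).$$
The projection $\Omega_O\to O\setminus Z$ is a bundle of open hemispheres, hence a homotopy equivalence.

Let $\tau\in H^b(U,U\setminus Z)$ be the pullback by $\Pi$ of the generator of $H^b(\mathbb R^b,\mathbb R^b\setminus0)$. On $\Omega_O$, the segment from $\xi$ to $\Pi(x)$ misses zero. The exact sequence of the triple $(O\times\mathbb B,O\times\mathbb S,\Omega_O)$ therefore reads
$$\cdots\to H^j(O)\xrightarrow{\ \cup\tau\ }H^{j+b}(O,O\setminus Z)\to H^{j+b}(O\times\mathbb S,\Omega_O)\to H^{j+1}(O)\to\cdots.\tag{2.1}$$

*Global vanishing.* Apply (i), the Leray bound over $\mathbb S$, and duality. They show that the homology of $(U\times\mathbb S,\Omega_U)$ vanishes in degrees below $\rho$, and so does its cohomology. Hence
$$\cup\tau:H^j(U)\to H^{j+b}(U,U\setminus Z)\tag{2.2}$$
is bijective for $j<\rho-b$ and injective for $j=\rho-b$.

*Local vanishing.* Fix $x\in Z$ and let $\mathcal K=R\Gamma_{\{q\le0\}}\mathbb Z$ on $U\times\mathbb S$. If $dq\ne0$ at $(x,\xi)$, the stalk of $\mathcal K$ there is zero. Otherwise, (ii) and the Morse lemma with parameters give local coordinates in which $q=|v|^2+h(v')$, with $v\in\mathbb R^\rho$ and $h(0)=0$. Apply Lemma 2.1(1) and duality on neighbourhoods $\{|v|<\varepsilon\}\times O'$ with $|h|<\varepsilon^2$ on $O'$. This shows that the stalk has no cohomology below degree $\rho$. Since $\mathbb S$ is compact,
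$$\varinjlim_{O\ni x}H^l(O\times\mathbb S,\Omega_O)=H^l(\{x\}\times\mathbb S,\mathcal K)=0\qquad(l<\rho).$$

*Conclusion.* The class $\tau$ defines a morphism $\mathbb Z_Z\to(R\Gamma_Z\mathbb Z)|_Z[b]$ in the derived category of sheaves on $Z$. By (2.1) and the local vanishing, its cone has no cohomology sheaves below degree $\rho-b$. Thus $H^j(Z)\to H^{j+b}(U,U\setminus Z)$ is bijective for $j<\rho-b$.

The composite of this map with restriction from $U$ is (2.2). It follows that $H^j(U,Z)=0$ for $j\le\rho-b$. A semialgebraic pair has finitely generated homology, so $H_j(U,Z)=0$ for $j<\rho-b$. The last assertion is (2.2) with $j=0$. ∎

## 3. Spinors and the period quadrics

In §§3–4 we assume $d\ge14g+6r$, since otherwise Theorem A is vacuous. We use the spinor representation [KS]. The map
$$\phi(x)=\big(x_1^2-x_2^2,\ i(x_1^2+x_2^2),\ 2x_1x_2\big)$$
identifies $(\mathbb C^2\setminus0)/\pm1$ with $\mathbf A$, equivariantly for $SU(2)\to SO(3)$. For $a\in\mathbb R^3\setminus0$, the quadratic form $a\cdot\phi$ has determinant $-|a|^2$, so it is nondegenerate.

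The bundle $K(D)$ has $2^{2g}$ square roots $L$, each of degree $d$. For each one, fix an isomorphism $L^{\otimes2}\cong K(D)$. Let $\Gamma_L$ be the space of continuous nowhere vanishing sections of $L^{\oplus2}$. It is nonempty and connected, because $\mathbb C^2\setminus0$ is 2-connected. Put
$$W=H^0(L)^{\oplus2},\qquad U=W\cap\Gamma_L,\qquad W^\circ=\{x\in W:x(p_j)\ne0\text{ for all }j\}.$$
Define the period map and its zero set by
$$\Pi(x)=\Re[\phi(x)]\in H^1(M,\mathbb R^3),\qquad Z_L=U\cap\Pi^{-1}(0).$$

The local lifts to $L^{\oplus2}$ of an element of $\mathcal F(\Sigma,D)$ form a double cover of $\Sigma$. Twisting $L$ by a 2-torsion bundle changes this cover by the corresponding class in $H^1(\Sigma,\mathbb Z/2)$. So a global lift exists for exactly one $L$, and
$$\mathcal F(\Sigma,D)=\coprod_L\Gamma_L/\pm1,\qquad\mathcal M(\Sigma,D)=\coprod_LZ_L/\pm1.\tag{3.1}$$

Fix $L$ and a nonzero linear functional on $H^1(M,\mathbb R^3)$. By Poincaré duality, its composite with $\Pi$ is $\Re Q$, where
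$$Q(x)=\int_M\eta\wedge\phi(x).$$
Here $\eta$ is a closed, compactly supported $\mathbb R^3$-valued 1-form whose class in $H_c^1(M,\mathbb R^3)$ is nonzero. The dot product is understood in the integrand.

The cone $\mathbf A$ is irreducible and spans $\mathbb C^3$. We can therefore choose $v\in\mathbb C^2\setminus0$ as follows, writing $\eta_v=\eta\cdot\phi(v)$.

- **Case I:** $\eta$ is not exact on $\Sigma$. Choose $v$ so that $\eta_v$ is not exact on $\Sigma$.
- **Case II:** $\eta=dF$ on $\Sigma$. Then $F$ is a constant $F_j\in\mathbb R^3$ near $p_j$, and the $F_j$ are not all equal. Choose $v$ so that $F_i\cdot\phi(v)\ne F_j\cdot\phi(v)$ whenever $F_i\ne F_j$.

Define a symmetric form on $H^0(L)$ by $B(s,s')=\int\eta_v\wedge ss'$. Then $Q(sv)=B(s,s)$.

Let $\mathrm{Conf}_k(M)$ be the variety of $k$-element subsets of $M$, where $k\ge0$. For $S\in\mathrm{Conf}_k(M)$ put
$$V_S=H^0(L(-E-S)),\qquad N_S=\ker(B|_{V_S}).$$
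Restricting $Q$ to $V_Sv$ gives
$$\operatorname{rank}\big(Q|_{V_S^{\oplus2}}\big)\ge\dim V_S-\dim N_S.\tag{3.2}$$

The following estimate is independent of $d$.

**Proposition 3.1.** *Let $T\subset\mathrm{Conf}_k(M)$ be a complex submanifold of dimension $\beta$ on which $\dim V_S$ and $\dim N_S$ are constant. Let $S\in T$. Suppose that $dQ_x$ vanishes on $V_S^{\oplus2}$ for some $x\in W^\circ$. Then*
$$\dim N_S\le k-\beta+4g+2r.$$

*Proof.* **Step 1: a quadratic differential.** Let $s\in N_S$. The form $\eta_v^{0,1}s$ vanishes near $E$, so we may regard it as a smooth $(0,1)$-form with values in
$$L(-D+E+S)=K\otimes L(-E-S)^{-1}.$$
It pairs to zero with $V_S$. By Serre duality, it equals $\bar\partial\psi$ for a smooth section $\psi$ of this bundle. Choose $\psi$ linearly in $s$.

Let $f$ be a primitive of $\eta_v$ on $\widetilde\Sigma$. In Case II take $f=F\cdot\phi(v)$. Then
$$y=fs-\psi$$
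is a meromorphic section of the pullback of $L$. It has at most simple poles over $S$ and no other poles. A deck transformation adds a constant multiple of $s$ to $y$. So the Wronskian
$$\theta(s)=s\,dy-y\,ds$$
descends to a meromorphic section of $L^{\otimes2}\otimes K=K^{\otimes2}(D)$ on $\Sigma$.

Near $p_j$, the function $f$ is constant and $\psi$ is holomorphic. As sections of $L$, $s$ vanishes at $p_j$ and $\psi$ vanishes to order at least $m_j-1$. Thus $\theta(s)=\psi\,ds-s\,d\psi$ vanishes there to order at least $m_j-1$. We obtain a homogeneous quadratic map
$$\theta:N_S\to H^0(K^{\otimes2}(E+S)).$$

At $q\in S$, use a centred coordinate $z$ and a frame of $L$ whose square is $dz$. If $s=s_qz+\cdots$ and $y=y_q/z+\cdots$, then
$$\theta(s)=(-2s_qy_q/z+\cdots)\,dz^2 .$$

**Step 2: the image of $\theta$.** Let $(\dot q)_{q\in S}$ be the tangent vector of a holomorphic curve $S(t)$ in $T$ with $S(0)=S$. The spaces $N_{S(t)}$ form a holomorphic subbundle of the trivial bundle with fibre $H^0(L(-E))$. Extend $s$ to a section $s(t)$ of this subbundle. Differentiating $B(s(t),s(t))=0$ and $s(t)|_{S(t)}=0$ gives
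$$B(s,\dot s)=0,\qquad\dot s(q)=-s_q\dot q.$$

The $(1,0)$-form $\psi\dot s$ is smooth on $\Sigma\setminus S$, and $d(\psi\dot s)=\eta_v\wedge s\dot s$. Near $q\in S$ it differs from $-y\dot s$ by a smooth form. Stokes' theorem gives
$$0=B(s,\dot s)=-2\pi i\sum_{q\in S}s_qy_q\dot q.$$
So the polar coefficients of $\theta(s)$ at $S$ annihilate the tangent space of $T$. Therefore $\theta$ takes values in a vector space of dimension at most
$$k-\beta+h^0(K^{\otimes2}(E))\le k-\beta+3g+r.\tag{3.3}$$

**Step 3: the zero set of $\theta$.** We claim that $\dim\theta^{-1}(0)\le g+r$. Suppose $s\ne0$ and $\theta(s)=0$. Then $y=cs$ for a constant $c$, so $(f-c)s=\psi$. In particular, $f$ descends to $\Sigma$. This is impossible in Case I.

In Case II, define the nonempty sets $J_i=\{j:F_j\ne F_i\}$ and the line bundles
$$\Lambda_i=L\Big(-E-S-\sum_{j\in J_i}(m_j-1)p_j\Big).$$
Choose $i$ with $f(p_i)=c$ if there is one, and arbitrarily otherwise. By the choice of $v$, we have $f(p_j)\ne c$ for $j\in J_i$. So $s$ vanishes to order at least $m_j-1$ at these points. Hence
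$$\theta^{-1}(0)\subset\bigcup_iH^0\Big(\Lambda_i\big(\textstyle\sum_{j\in J_i}p_j\big)\Big).$$
It suffices to show that $H^1(\Lambda_i)\ne0$ for every $i$. Indeed, $\Lambda_i$ is then a subsheaf of $K$, so $h^0(\Lambda_i)\le g$.

Suppose instead that $H^1(\Lambda_i)=0$, and fix $j\in J_i$. Then there is $s'\in H^0(\Lambda_i(p_j))$ which vanishes to order exactly $m_j-1$ at $p_j$, as a section of $L$. Since $m_j\ge2$, we have $s'\in V_S$. For $e\in\mathbb C^2$, Stokes' theorem shows that $dQ_x(s'e)$ is a fixed nonzero multiple of
$$\sum_{l\in J_i}(F_l-F_i)\cdot\operatorname{Res}_{p_l}d\phi_x(s'e).$$
Only $l=j$ contributes. In a local frame, that term is a nonzero multiple of $(F_j-F_i)\cdot d\phi_{x(p_j)}(e)$. It is nonzero for some $e$, because $x(p_j)\ne0$ and $(F_j-F_i)\cdot\phi$ is nondegenerate. This contradicts the hypothesis on $x$ and proves the claim.

The proposition follows from (3.3) and the fibre dimension theorem applied to $\theta^{-1}(0)$. ∎

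## 4. Proof of Theorem A and its corollary

We apply Lemma 2.2 to $\Pi:U\to H^1(M,\mathbb R^3)$ with
$$m=4(d+1-g),\qquad b=3(2g+r-1),\qquad\rho=d+1-8g-3r.$$
Fix a nonzero functional on the target, and keep the notation of §3.

**Hypothesis (ii).** A critical point of $\Re Q$ in $U$ is a critical point of $Q$. If one exists, Proposition 3.1 with $k=0$ and (3.2) give
$$\operatorname{rank}Q\ge(d+1-g-r)-(4g+2r)\ge\rho.$$
The real part of a complex quadratic form of rank $a$ has $a$ positive eigenvalues. So (ii) holds.

**Hypothesis (i).** Put $C=\{x\in W^\circ:\Re Q(x)\le0\}$ and
$$X_k=\{(S,x)\in\mathrm{Conf}_k(M)\times C:x|_S=0\}.$$
Let $\pi_k:X_k\to C$ be the projection, and let $\mathrm{sgn}$ be the sign local system pulled back from $\mathrm{Conf}_k(M)$.

Elements of $C$ do not vanish on $E$, so $X_1$ is closed in $\Sigma\times C$. Thus $\pi_1$ is proper, and its fibres have at most $d$ points. Its alternating Čech complex gives an exact sequence of sheaves on $C$:
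$$0\to j_!\mathbb Z_{C\cap U}\to\mathbb Z_C\to\pi_{1!}\mathbb Z\to\pi_{2!}\mathrm{sgn}\to\cdots\to\pi_{d!}\mathrm{sgn}\to0 .$$
Here $j$ is the inclusion of $C\cap U$. Exactness is checked on stalks. At $x\notin U$, the complex is the augmented cochain complex of the simplex whose vertices are the zeros of $x$.

We get a spectral sequence
$$E_1^{k,l}=H_c^l(X_k,\mathrm{sgn})\ \Longrightarrow\ H_c^{k+l}(C\cap U).$$
It suffices to show that $E_1^{k,l}=0$ for $k+l>m-\rho$.

Stratify $\mathrm{Conf}_k(M)$ by finitely many smooth locally closed subvarieties on which the constructible functions
$$a=\dim V_S,\qquad a'=h^0(L(-S)),\qquad\nu=\dim N_S$$
are constant. By the exact sequences for $H_c^*$, we may work over one stratum $T$, of complex dimension $\beta\le k$.

The fibre of $X_k$ over $S\in T$ is $C\cap H^0(L(-S))^{\oplus2}$. Project it to $H^0(L(-S))^{\oplus2}/V_S^{\oplus2}$, which has real dimension $4(a'-a)$. Each coset of $V_S^{\oplus2}$ is contained in $W^\circ$ or disjoint from it. So the nonempty fibres of this projection are sets $\{\Re Q\le0\}$ in affine spaces of real dimension $4a$ contained in $W^\circ$.

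Suppose first that, for every $S\in T$, the restrictions of $Q$ to these affine spaces have no critical points. Then the stratum contributes nothing, by Lemma 2.1(2).

Otherwise, Proposition 3.1 gives $\nu\le k-\beta+4g+2r$. Also $a'>0$, so $a'\le d-k+1$, and clearly $a\ge a'-r$. By (3.2), Lemma 2.1(2) and two applications of the Leray bound, the stratum contributes only in degrees
$$l\le2\beta+4a'-(a-\nu).$$
In those degrees,
$$k+l\le2k+\beta+3a'+4g+3r\le3(d+1)+4g+3r=m-\rho.$$
This proves (i).

**Conclusion.** We have $\rho-b=d-14g-6r+4$. By Lemma 2.2, $Z_L\to U$ is a homology isomorphism in degrees $i\le d-14g-6r$.

Next we use Aumonier's form of Segal's theorem, [Au, Theorem 1.1], with jets of order zero. It concerns an $N$-jet ample vector bundle on a smooth projective variety, and a closed subvariety of its total space whose codimension exceeds the dimension of the base. It says that the inclusion of holomorphic sections avoiding the subvariety into continuous sections avoiding it is a homology isomorphism in degrees below $N$.

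By Riemann–Roch, $L^{\oplus2}$ is $(d-2g)$-jet ample. Its zero section has codimension two. Hence $U\to\Gamma_L$ is a homology isomorphism in degrees below $d-2g$, which includes our range.

Finally, choose a frame of $L$ at $p_1$. The map $x\mapsto x(p_1)/|x(p_1)|\in S^3$ is $SU(2)$-equivariant, and $SU(2)$ preserves $Z_L$. So the inclusion $Z_L\to\Gamma_L$ is a product map $SU(2)\times Z'\to SU(2)\times\Gamma'$. Its retract $Z'\to\Gamma'$ is a homology isomorphism in the same range. By the Künneth theorem, so is its quotient $SO(3)\times Z'\to SO(3)\times\Gamma'$. Together with (3.1), this proves Theorem A. ∎

*Proof of the corollary.* The count in (1) follows from Theorem A and (3.1). Each component of $\mathrm{Map}(\Sigma,SO(3))$ is rationally $K(\mathbb Q,1)\times K(\mathbb Q^{2g},2)\times K(\mathbb Q,3)$. This gives the Betti numbers.

For (2), we first show that $Z_L$ contains a regular point of $\Pi$. We may assume $b>0$. By the last assertion of Lemma 2.2 and duality, $\dim Z_L\ge m-b$. By the rank bound proved for (ii), the critical points of $\Pi$ in $U$ form a semialgebraic set of dimension at most
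$$(b-1)+(m-2\rho)<m-b.$$
So a regular point exists. By the implicit function theorem, it persists under small deformations of $(\Sigma,D,L)$.

Each $Z_L/\pm1$ is path connected. Hence the deformation classes of surfaces correspond to the components of the moduli space of triples $(\Sigma,D,L)$.

If all $m_j$ are even, $L(-D/2)$ is a theta characteristic. Classically, its parity is its only deformation invariant, and both parities occur exactly when $g\ge1$. If some $m_j$ is odd, moving $p_j$ around a loop changes $L$ by the corresponding 2-torsion point of the Jacobian. These moves connect all the square roots. ∎

**Remark 4.1.** For $g=0$, the map in Theorem A factors up to homotopy through $SO(3)\times\mathrm{Rat}_d\to SO(3)\times\Omega^2S^3$. Here $\mathrm{Rat}_d$ is the space of based rational functions of degree $d$. By [CCMM], this map is not surjective on $H_{d+1}(\,\cdot\,;\mathbb F_2)$. So the coefficient of $d$ in Theorem A cannot be increased. The constants $14$ and $6$ have not been optimized.

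## 5. Proof of Theorem B

Fix a spin bundle $\kappa$, with $\kappa^{\otimes2}=K$. In a local coordinate $z$, we write its sections using a frame $\sqrt{dz}$. Let $\mathrm{Sym}$ be the space of complex symmetric $2\times2$ matrices.

Call a meromorphic section $x$ of $\kappa^{\oplus2}$ **admissible** if its two components are linearly independent over $\mathbb C$, its poles are simple, and the matrix of 1-forms $xx^T$ is exact. If $x=a/z+b+\cdots$, then
$$\operatorname{Res}(xx^T)=ab^T+ba^T.\tag{5.1}$$
For $a\ne0$, this vanishes exactly when $b=0$.

An admissible $x$ without zeros gives a null immersion $\int\phi(x)$ with simple poles. Its real part is a nonflat complete minimal immersion with embedded planar ends, and it induces the spin structure $\kappa$ [KS].

We first construct an admissible section which may have zeros. We then remove the zeros without changing $\Sigma$ or $\kappa$.

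**Lemma 5.1.** *There is an admissible section with at most $16g+4$ poles and at most $5g$ zeros.*

*Proof.* Fix $p\in\Sigma$. The space $H^0(\kappa((2g+1)p))$ has dimension $2g+1$. For $\sigma$ in this space, $\sigma^2$ has no residue, so its exactness amounts to $2g$ homogeneous quadratic equations. Hence there is $\sigma\ne0$ with $\sigma^2=d\varphi$, where $\varphi:\Sigma\to\mathbb P^1$ has degree $\delta\le4g+1$.

For $ae-bc=1$, we may replace $(\varphi,\sigma)$ by $\big(\frac{a\varphi+b}{c\varphi+e},\frac{\sigma}{c\varphi+e}\big)$. So we can assume that $\infty$ and the cube roots of unity are regular values of $\varphi$. Put
$$x^0=\frac{\sigma}{\varphi^3-1}\begin{pmatrix}\varphi^3+2\\ \varphi\end{pmatrix}.$$
The three entries of $x^0(x^0)^T$ are the differentials of
$$\varphi-\frac{3\varphi}{\varphi^3-1},\qquad-\frac{\varphi^2}{\varphi^3-1},\qquad-\frac1{3(\varphi^3-1)}.$$
So $x^0$ is admissible, with $4\delta$ simple poles. The ratio of its components has degree $3\delta$. It therefore has $(g-1+4\delta)-3\delta\le5g$ zeros, counted with multiplicity. ∎

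**Proposition 5.2.** *Let $x^0$ be admissible, with pole set $P$ and zero set $N$. Then there is an admissible section without zeros and with at most*
$$|P|+4\,(6g+2|P|+2|N|-3)$$
*poles.*

*Proof.* Choose a closed disc $\Omega\subset\Sigma$ containing $P\cup N$ in its interior, and identify it with one lift to $\widetilde\Sigma$. Choose closed 1-forms $\eta_1,\dots,\eta_{2g}$ which vanish near $\Omega$ and represent a basis of $H^1(\Sigma,\mathbb C)$. Choose a coordinate disc $\Delta\subset\Omega\setminus(P\cup N)$ on which $x^0$ and $(x^0)'$ are pointwise independent.

**Step 1: where to put the new ends.** Let $\mathcal Y$ be the space of meromorphic sections $y$ of $\kappa^{\oplus2}$ on $\widetilde\Sigma$ such that:

- $y$ has at most simple poles over $P\cup N$, and no other poles;
- $\gamma^*y-y\in\mathrm{Sym}\cdot x^0$ for every deck transformation $\gamma$.

This space will contain all the obstructions to deforming $x^0$. The monodromy of $y$ is a homomorphism $\pi_1(\Sigma)\to\mathrm{Sym}$. Since $P\ne\emptyset$, Riemann–Roch gives
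$$\dim\mathcal Y\le6g+2|P|+2|N|.$$

For $n\in\{2,4\}$ and $w\in\Delta$, define
$$c_{n,j}=\frac{2n}{n-1-2j},\qquad\Lambda_{w,n}(y)=\sum_{j=0}^{n-1}c_{n,j}\,(x^0_j)^Ty_{n-1-j}.$$
Here $x^0_j,y_j\in\mathbb C^2$ denote the Taylor coefficients at $w$. These functionals vanish on $\mathrm{Sym}\cdot x^0$, because $c_{n,n-1-j}=-c_{n,j}$.

*Claim.* If $\Lambda_{w,2}(y)=\Lambda_{w,4}(y)=0$ for all $w\in\Delta$, then $y\in\mathrm{Sym}\cdot x^0$.

To prove this, put $u=(x^0,y):\Delta\to\mathbb C^4$. Give $\mathbb C^4$ the symplectic form $\omega((x,y),(\tilde x,\tilde y))=x^T\tilde y-\tilde x^Ty$. Write $\omega_{jl}=\omega(u_j,u_l)$ for the Taylor coefficients $u_j$ at $w$. Then
$$\Lambda_{w,2}=4\omega_{01},\qquad\Lambda_{w,4}=\tfrac83\omega_{03}+8\omega_{12}.$$
The vanishing of $\Lambda_{w,2}$ for all $w$ says that $\omega(u,u')\equiv0$. Taking Taylor coefficients gives $\omega_{02}=0$ and $3\omega_{03}+\omega_{12}=0$. The vanishing of $\Lambda_{w,4}$ now forces $\omega_{12}=0$.

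So $u,u',u''$ span an isotropic subspace at every point, and such a subspace has dimension at most two. Since $u$ and $u'$ are independent, their span is a constant Lagrangian plane. It projects isomorphically to the first factor $\mathbb C^2$, so it is the graph of a symmetric matrix $A$. Thus $y=Ax^0$ on $\Delta$, and hence on $\widetilde\Sigma$. This proves the claim.

The functionals depend holomorphically on $w$. We can therefore choose, one at a time, distinct points $w_1,\dots,w_\ell\in\Delta$ and integers $n_\alpha\in\{2,4\}$ such that
$$\bigcap_\alpha\ker\Lambda_{w_\alpha,n_\alpha}=\mathrm{Sym}\cdot x^0,\qquad\ell\le\dim\mathcal Y-3.\tag{5.2}$$

Choose three further points $o_1,o_2,o_3\in\Delta$ at which the values of $x^0$ are pairwise independent. Then the matrices $x^0(o_i)x^0(o_i)^T$ form a basis of $\mathrm{Sym}$. We temporarily allow poles at these points, to account for the residue theorem.

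**Step 2: the equations.** For small $t\in\mathbb C^\ell$, let $G_t$ be the sum of $P+o_1+o_2+o_3$ and the zero divisors in $\Delta$ of the polynomials $(z-w_\alpha)^{n_\alpha}-t_\alpha$. Since $H^1(\kappa(G_t))=0$, the space
$$\mathcal X=\{(t,x):x\in H^0(\kappa(G_t))^{\oplus2}\}$$
is a holomorphic vector bundle over a neighbourhood of $0\in\mathbb C^\ell$. It contains $(t,x^0)$ for every $t$.

Near $w_\alpha$, translate the coordinate so that $w_\alpha=0$, and write $n=n_\alpha$ and $t=t_\alpha$. By Weierstrass division, there is a unique decomposition
$$x=\frac{\sum_{j<n}R_jz^j}{z^n-t}+\sum_{j<n}z^jf_j(z^n),\tag{5.3}$$
with $R_j\in\mathbb C^2$ and $f_j$ holomorphic. These data depend holomorphically on the point of $\mathcal X$.

Fix centred coordinates at the points of $P\cup N$. At $q\in N$, write $x^0=z^{\mu}(a_q+O(z))$ with $a_q\ne0$, and choose $e_q\in\mathbb C^2$ independent of $a_q$. For $\tau\in\mathbb C$, consider these holomorphic equations on $\mathcal X$:

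- (a) the constant Laurent coefficient of $x$ vanishes at every point of $P$;
- (b) $R_j=c_{n,j}\,t\,f_j(t)$ at every $w_\alpha$, for $0\le j<n$;
- (c) $\det(\operatorname{res}_{o_i}x,\ x^0(o_i))=0$ for $i=1,2,3$, where $\operatorname{res}$ is the polar coefficient;
- (d) $\int_\Sigma\eta_k\wedge xx^T=0$ in $\mathrm{Sym}$, for $k=1,\dots,2g$;
- (e) $x(q)=\tau e_q$ for every $q\in N$.

The point $(0,x^0)$ solves them for $\tau=0$.

**Step 3: the differentials of the equations are independent at $(0,x^0)$.** Suppose that a linear combination of them vanishes. On a vector $v\in H^0(\kappa(G_0))^{\oplus2}$ tangent to the fibre, this relation can be written as
$$\int_\Sigma(\eta x^0)^T\wedge v-2\pi i\sum_p\operatorname{Res}_p(\pi_p^Tv)=0.\tag{5.4}$$
Here $\eta=\sum A_k\eta_k$ with $A_k\in\mathrm{Sym}$, and $p$ runs over $P$, $N$, the $o_i$ and the $w_\alpha$. In centred coordinates, the local sections $\pi_p$ are
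$$\pi_p=\lambda_p/z\quad(p\in P\cup N),\qquad\pi_{o_i}=\lambda_i,\qquad\pi_{w_\alpha}=\sum_{j<n}\lambda_{\alpha,j}z^{n-1-j},$$
where $\lambda_i^Tx^0(o_i)=0$. The matrices $A_k$ and the vectors $\lambda$ encode the coefficients of the combination. We must show that they all vanish.

Let $\chi_p$ be cutoff functions equal to $1$ near $p$, with small disjoint supports in $\Omega$. Equation (5.4) says that the smooth form
$$\eta^{0,1}x^0+\sum_p(\bar\partial\chi_p)\pi_p$$
pairs to zero with $H^0(\kappa(G_0))^{\oplus2}$. By Serre duality, it equals $\bar\partial\psi$ for a smooth section $\psi$ of $\kappa(-G_0)^{\oplus2}$.

Let $A$ be the primitive of $\eta$ on $\widetilde\Sigma$ which vanishes on $\Omega$. Then
$$y=Ax^0+\sum_p\chi_p\pi_p-\psi$$
belongs to $\mathcal Y$. At each marked point $p\in\Omega$, the difference $y-\pi_p$ is holomorphic and vanishes to order at least the multiplicity of $p$ in $G_0$. In particular, $y(o_i)=\lambda_i$, and $y_{n-1-j}=\lambda_{\alpha,j}$ at $w_\alpha$.

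Now evaluate the relation on the derivative of $(t,x^0)$ with respect to $t_\alpha$. Only equation (b) at $w_\alpha$ varies, and we get
$$\Lambda_{w_\alpha,n_\alpha}(y)=\sum_jc_{n,j}\lambda_{\alpha,j}^Tx^0_j=0.$$
By (5.2), $y=A_0x^0$ for some $A_0\in\mathrm{Sym}$. The conditions on the $\lambda_i$ give $x^0(o_i)^TA_0x^0(o_i)=0$ for $i=1,2,3$. Hence $A_0=0$ and $y=0$.

The monodromy of $y$ along $\gamma$ is $(\int_\gamma\eta)x^0$, so every $A_k$ vanishes. The local description of $y$ shows that every $\pi_p$ vanishes. This proves independence.

By the implicit function theorem, the equations have solutions $(t(\tau),x^\tau)$, holomorphic in small $\tau$ and equal to $(0,x^0)$ at $\tau=0$.

**Step 4: $x^\tau$ is admissible.** Consider (5.3) at $w_\alpha$. If $t=0$, then (b) gives $R_j=0$, so there is no pole. If $t\ne0$, the poles are simple. At a root $\varepsilon$ of $z^n=t$, the constant Laurent coefficient is
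$$\sum_{j<n}\varepsilon^j\Big(f_j(t)-\frac{n-1-2j}{2nt}R_j\Big),$$
which vanishes by (b). By (a) and (5.1), the form $x^\tau(x^\tau)^T$ therefore has residues only at the $o_i$.

By (c), near $o_i$ we have $x^\tau=\mu_ix^0(o_i)/z+b_i+\cdots$, where $\mu_i\in\mathbb C$ and $b_i\to x^0(o_i)$ as $\tau\to0$. The residue theorem gives
$$\sum_{i=1}^3\mu_i\big(x^0(o_i)b_i^T+b_ix^0(o_i)^T\big)=0.$$
For small $\tau$ the three matrices are independent, so every $\mu_i$ is zero. Thus $x^\tau$ has no pole at any $o_i$.

Now $x^\tau(x^\tau)^T$ has no residues, and (d) says that it is exact. The components of $x^\tau$ remain independent for small $\tau$. So $x^\tau$ is admissible, with at most $|P|+4\ell$ poles.

**Step 5: $x^\tau$ has no zeros for small $\tau\ne0$.** Suppose there are zeros along a sequence of nonzero $\tau\to0$. Away from $P$ and the $w_\alpha$, we have $x^\tau\to x^0$ locally uniformly. Near a point of $P$, we have $zx^\tau\to zx^0\ne0$. So, after passing to a subsequence, the zeros converge to a point $q\in N$ or to some $w_\alpha$.

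Near $q\in N$, equation (e) gives
$$x^\tau=z^\mu\big(a_q+O(z)\big)+\tau\big(e_q+O(z)\big),$$
with errors uniform in $\tau$. The two bracketed vectors are independent for small $z$. So there is no zero near $q$.

Near $w_\alpha$, if $t=0$ then $x^\tau$ is holomorphic and close to $x^0$, so it has no zero. We may therefore assume $t\ne0$. Put $\epsilon=|z|^n+|t|$. Equations (5.3) and (b) give
$$(z^n-t)x^\tau=\big(z^n+(c_{n,0}-1)t\big)f_0(t)+z\big(z^n+(c_{n,1}-1)t\big)f_1(t)+O(\epsilon^2+|z|^2\epsilon).$$
The vectors $f_0(t)$ and $f_1(t)$ converge to the independent vectors $x^0(w_\alpha)$ and $(x^0)'(w_\alpha)$. Along the sequence of zeros, both scalar coefficients are therefore $O(\epsilon^2+|z|^2\epsilon)$.

The first coefficient gives $z^n/t\to1-c_{n,0}\ne0$. Hence $\epsilon$ is comparable to both $|t|$ and $|z|^n$. Since $n\ge2$, the second coefficient then gives $z^n/t\to1-c_{n,1}$. This contradicts $c_{n,0}\ne c_{n,1}$. ∎

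*Proof of Theorem B.* Lemma 5.1 and Proposition 5.2 give an admissible section without zeros and with at most
$$16g+4+4(48g+5)=208g+24$$
poles. This proves the first part.

Compose the resulting minimal immersion with an orientation-preserving Möbius transformation which sends a point off the surface to infinity. By [B2], the result extends over the embedded planar ends to a smooth conformal Willmore immersion of $\Sigma$. Its energy $\int H^2\,dA$ is $4\pi$ times the number of ends.

This immersion induces $\kappa$ on the punctured surface. It therefore induces $\kappa$ on $\Sigma$, because restriction on $H^1(\,\cdot\,;\mathbb Z/2)$ is injective. Two immersions of a closed oriented surface into $\mathbb R^3$ are regularly homotopic exactly when they induce the same spin structure [Pin, KS]. Since $\kappa$ was arbitrary, the second part follows. ∎

## 6. Proof of Theorem C

Let $\mathscr A\subset\mathscr O$ denote either of the pairs in parts (2) and (3). We use two known facts.

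- $\mathscr O$ is a metrizable ANR ([La]; see [AFL, §8]).
- If $P$ is a compact Hausdorff space and $f_t:P\to\mathscr O$ is a homotopy with $f_0(P)\subset\mathscr A$, then $f_t$ can be uniformly approximated by homotopies in $\mathscr A$ with the same initial map [AFL, Theorem 2.6 and Corollary 2.8].

The second fact controls only one end of a homotopy. Iterating it infinitely often controls both.

**Lemma 6.1.** *If also $f_1(P)\subset\mathscr A$, the approximating homotopy can be chosen to end at $f_1$.*

*Proof.* Fix $\varepsilon>0$. Since $\mathscr O$ is an ANR and $P$ is compact, there are $\delta_j>0$ with the following property. Every map $\delta_j$-close to $f_1$ is homotopic to $f_1$ through maps $2^{-j}\varepsilon$-close to $f_1$.

Approximate $f_t$ within $\min(\varepsilon,\delta_1)$ by a homotopy in $\mathscr A$ from $f_0$ to a map $g_1$. Suppose $g_j:P\to\mathscr A$ is $\delta_j$-close to $f_1$. Join it to $f_1$ by a small homotopy as above. Approximate that homotopy within $\min(2^{-j}\varepsilon,\delta_{j+1})$ by one in $\mathscr A$ starting at $g_j$, and call its endpoint $g_{j+1}$.

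Run the first homotopy on almost all of $[0,1]$, and the others on consecutive intervals accumulating at $1$. The concatenation converges uniformly to $f_1$, so it extends continuously to time $1$. The extension takes values in $\mathscr A$, and it approximates $f_t$ as closely as we wish. ∎

Let $\mathscr O'$ be the union of the path components of $\mathscr O$ which meet $\mathscr A$. It is open, hence an ANR. The second fact, with $P$ a point, shows that $\mathscr A$ is dense in $\mathscr O'$.

Let $f:(\mathbb B^k,\partial\mathbb B^k)\to(\mathscr O',\mathscr A)$, with $k\ge1$. By density and local path connectedness, an arbitrarily small change near the centre makes $f(0)\in\mathscr A$. View $f$ as a homotopy from $f|_{\partial\mathbb B^k}$ to the constant map $f(0)$, and apply Lemma 6.1. The new homotopy also ends at a constant map, so it defines a map $\mathbb B^k\to\mathscr A$.

Thus $f$ can be approximated by maps into $\mathscr A$ with the same boundary values. Sufficiently close maps into an ANR are homotopic relative to the set where they agree. Hence $O\cap\mathscr A\to O$ is a weak homotopy equivalence for every open $O\subset\mathscr O'$.

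Toruńczyk [To, §§2–3] proved that a subset of an ANR with this property is an ANR, and that its inclusion is a homotopy equivalence. This proves (3).

For (2), every component of $\mathscr O^1(M,\mathbf A)$ contains an algebraic form ([ALa]; see [AFL, Corollary 2.3]). So $\mathscr O'=\mathscr O$ in that case.

For (1), let $\mathrm{CMI}_{\rm nf}$ denote the space of all nonflat conformal minimal immersions. Consider the commutative square
$$\begin{array}{ccc}\mathrm{CMI}_*(M,\mathbb R^n)&\hookrightarrow&\mathrm{CMI}_{\rm nf}(M,\mathbb R^n)\\ \partial\downarrow&&\downarrow\partial\\ \mathscr A^1(M,\mathbf A)&\hookrightarrow&\mathscr O^1(M,\mathbf A).\end{array}$$
The vertical maps are weak equivalences by [AFL, Theorem 1.1] and [FL]. The bottom map is an equivalence by (2). Hence the top map is a weak equivalence. By the Oka principle, $\mathscr O^1(M,\mathbf A)$ is weakly equivalent to $\mathscr C(M,\mathbf A)$. ∎
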